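\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coroll}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{rk}{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
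\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\TV}[1]{\left\|#1\right\|_{\mathrm{TV}}}
\newcommand{\HS}[1]{\left\|#1\right\|_{\mathrm{HS}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\En}{En}

\title{Nonlinear Interactions Accelerate Random Walks\\ Modulo Every Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given $d\geq 2$ and a prime $p$, we study Markov chains $X_{t}=F(X_{t-1})+B_t$ on $\Fp^d$, where $F$ is a nonlinear polynomial bijection and the $B_t$ are bounded iid increments. The main case is the shift register $F(x_0,\dots,x_{d-1})=(x_1,\dots,x_{d-1},f(x_0)+g(x_1,\dots,x_{d-1}))$, with $f$ any nonlinear permutation polynomial and $g$ any nonconstant polynomial, both of bounded degree. For increments of full rank we prove that the chain mixes in $O(\log p)$ steps. This order is optimal, and there is no exceptional set of primes, coefficients or starting points. The same bound holds for scalar recursions such as $Y_{t+1}=Y_t+Y_{t-1}^3+B_t$, and for nonlinear maps coupled by a generic integer matrix in dimension $d\geq3$. For these families this answers the question of Dubail and Massouli\'e on nonlinear interactions. Unlike the affine case, the speed-up comes from expansion, so we also obtain new explicit expander graphs. The proof uses the ramification of $f$ to show that an almost invariant set is close to a matrix of low rank, and then shows that low rank cannot persist through an interaction.
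\end{abstract}

\section{Introduction, main results}

Chung, Diaconis and Graham \cite{CDG} discovered that the lazy random walk on a cycle of odd length $n$, which needs order $n^2$ steps to mix, needs only $O(\log n\log\log n)$ steps if its position is doubled before each move. Dubail and Massouli\'e \cite{DM} proved the same bound in dimension $d\geq 2$, with a hyperbolic integer matrix in place of the doubling. Such a matrix can be seen as a linear interaction between $d$ walks. They asked what happens when the interaction is nonlinear, in particular for the higher order recursions proposed by Chatterjee and Diaconis \cite{CD}. The difficulty is that the law of the chain is then no longer a convolution, so that its Fourier transform does not factorize. In this work we find the order of the mixing time for large families of nonlinear interactions modulo a prime.

\bigskip

Let $d\geq2$ and let $\mu$ be a probability measure on $\bZ^d$ with finite support. Given a prime $p$ and a bijection $F$ of $\Fp^d$, consider the Markov chain
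\begin{equation}\label{eq:chain}
X_t=F(X_{t-1})+B_t \mod p,\qquad t\geq1,
\end{equation}
where the $B_t$ are independent with law $\mu$. We write $P$ for its transition matrix and $U$ for the uniform measure on $\Fp^d$, which is stationary. Let $H$ be the subgroup of $\bZ^d$ generated by $\supp\mu-\supp\mu$. We say that $\mu$ has \emph{full rank} if $H$ has finite index in $\bZ^d$, and we then denote this index by $\gamma$.

A \emph{permutation polynomial} is a polynomial $f\in\Fp[x]$ which induces a bijection of $\Fp$. The basic example is $x^k$ with $k$ coprime to $p-1$. Our first result concerns the \emph{shift registers}
\begin{equation}\label{eq:register}
F(x_0,\dots,x_{d-1})=\bigl(x_1,\dots,x_{d-1},\,f(x_0)+g(x_1,\dots,x_{d-1})\bigr),
\end{equation}
in which the interaction $g$ is an arbitrary polynomial.

\begin{thm}\label{thm:register}
Let $d,D\geq2$ and let $\mu$ have full rank. There exists $C=C(d,D,\mu)$ with the following property. Let $p$ be a prime not dividing $\gamma$, let $f$ be a permutation polynomial of $\Fp$ with $2\leq\deg f\leq D$, and let $g\in\Fp[x_1,\dots,x_{d-1}]$ satisfy $1\leq\deg g\leq D$. Then the chain \eqref{eq:chain} with $F$ as in \eqref{eq:register} satisfies
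\begin{equation}\label{eq:mixing}
\max_{x\in\Fp^d}\TV{P^t(x,\cdot)-U}\leq C\,p^{d/2}e^{-t/C}\qquad\text{for all }t\geq0.
\end{equation}
In particular it mixes in $O(\log p)$ steps.
\end{thm}

\begin{rk}
After $t$ steps the chain can be in at most $\abs{\supp\mu}^t$ states. So $\log p$ is the exact order of the mixing time, here and in the next two theorems.
\end{rk}

\begin{rk}\label{rk:noise}
The rank assumption cannot be dropped. Take $d=2$, $g(y)=y-f(y)$, and let the noise act on the last coordinate only. Then $f(x_0)+x_1$ is preserved by $F$ and performs an ordinary random walk on $\Fp$, so that $\Omega(p^2)$ steps are needed.
\end{rk}

When the coupling $g$ is linear with integer coefficients, noise in the last coordinate is enough. We then get higher order recursions in the sense of \cite{CD}.

\begin{thm}\label{thm:recursion}
Let $d,D\geq2$, let $a_1,\dots,a_{d-1}$ be integers, not all zero, and let $(\epsilon_t)$ be iid integer random variables, bounded and not almost surely constant. There exists $C$ such that for every prime $p\geq C$ and every permutation polynomial $f$ of $\Fp$ with $2\leq\deg f\leq D$, the recursion
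\[
Y_{t+d}=f(Y_t)+a_1Y_{t+1}+\dots+a_{d-1}Y_{t+d-1}+\epsilon_{t+1} \mod p
\]
defines a chain $X_t=(Y_t,\dots,Y_{t+d-1})$ which satisfies \eqref{eq:mixing}.
\end{thm}

For instance the cubic Fibonacci walk $Y_{t+1}=Y_t+Y_{t-1}^3+\epsilon_t$, with $\epsilon_t$ uniform in $\{-1,0,1\}$, mixes in order $\log p$ steps along all primes $p\equiv2 \bmod 3$. For the linear Fibonacci walk, \cite{DM} gives this order for almost all moduli.

Our third result is a nonlinear version of the affine walk of \cite{DM}. Given an integer $d\times d$ matrix $A$ with $\det A\neq0$, consider the \emph{coupled maps}
\begin{equation}\label{eq:coupled}
F(x_1,\dots,x_d)=A\,\bigl(f_1(x_1),\dots,f_d(x_d)\bigr).
\end{equation}
The graph of $A$ has an arrow $j\to i$ whenever $A_{ij}\neq0$. We call $A$ \emph{admissible} if the two following conditions hold.
\begin{enumerate}[label=(A\arabic*)]
\item For some $r\geq1$, the graph of $A$ contains a path of length $r$ from every vertex to every vertex.
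\item List the linear forms $z_1,\dots,z_d,(Az)_1,\dots,(Az)_d$, keeping only one of any two proportional forms. Their squares are linearly independent over $\bQ$.
\end{enumerate}

\begin{thm}\label{thm:coupled}
Let $d,D\geq2$, let $A$ be admissible and let $\mu$ have full rank. There exists $C=C(A,D,\mu)$ such that \eqref{eq:mixing} holds for $F$ as in \eqref{eq:coupled}, for every prime $p$ not dividing $\gamma\det A$ and all permutation polynomials $f_i$ of $\Fp$ with $2\leq\deg f_i\leq D$.
\end{thm}

\begin{rk}
No assumption is made on the eigenvalues of $A$. The Fibonacci matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ is admissible. For $d\geq3$, so is the coupling $(Az)_i=2z_i+z_{i+1}$ with indices modulo $d$. In this example all $2d$ squares are independent. Hence for $d\geq3$ every integer matrix outside a proper algebraic subvariety is admissible.
\end{rk}

All three theorems come from an expansion property. Recall that graphs of bounded degree form an expander family if there is $c>0$ such that every set $S$ containing at most half of the vertices has at least $c\abs{S}$ outgoing edges.

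\begin{coroll}\label{cor:expander}
Let $p$ and $F$ range over the primes and maps of Theorem \ref{thm:register}, or over those of Theorem \ref{thm:coupled}. The graphs on $\Fp^d$ in which $x$ is joined to $F(x)$ and to $x+e$, for each standard basis vector $e$, form an expander family. For the maps of Theorem \ref{thm:recursion} the last basis vector suffices.
\end{coroll}

For example, the $4$-regular graphs on $\Fp^2$ with edges
\[
(x,y)\sim(x,y+1),\qquad (x,y)\sim(y,x^3+y),\qquad p\equiv2 \bmod 3,
\]
are expanders. This never happens when $F$ is a fixed matrix of $\mathrm{GL}_d(\bZ)$, because the graphs are then Schreier graphs of a solvable group.

\subsection{Relations with previous work}

In the affine case the sharpest one-dimensional result is the cutoff theorem of Eberhard and Varj\'u \cite{EV}, valid for almost all moduli. Chatterjee and Diaconis \cite{CD} showed that a uniformly random bijection gives logarithmic mixing. They also pointed out that explicit bijections with the required expansion are hard to find.

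For nonlinear bijections of $\Fp$ given by rational functions of bounded degree, He \cite{He} proved an upper bound $p^{1+o(1)}$ on the mixing time; see also Shkredov \cite{Shk}, and Diaconis, He and Isaacs \cite{DHI} for the squaring map. The order $\log p$ was obtained for $x\mapsto1/x$ by He, Pham and Xu \cite{HPX}. That map has degree one, which allows them to use the expansion of $\mathrm{SL}_2(\Fp)$ \cite{BG}. In higher dimension, Caprace and Kassabov \cite{CK} constructed expanders from groups of polynomial automorphisms with property (T). The maps considered here are not polynomial automorphisms, since their inverses involve $f^{-1}$, and we use neither a linear group nor property (T). We know of no earlier logarithmic bound for the chains above.

Several ingredients of the proof have a history. Bounding the number of large eigenvalues by counting closed paths is one half of the method of Sarnak and Xue \cite{SX} and of Bourgain and Gamburd \cite{BG}. The other half, high multiplicity of eigenvalues, is not available here, and the interaction takes its place. Our count of closed paths rests on Lemma \ref{lem:sparse}. This is a weak form, for all polynomials and in positive characteristic, of the theorems of White \cite{White} and Cohen \cite{Cohen} on the freeness of groups generated by translations and power maps. We also use the sum-product theorem of Bukh and Tsimerman \cite{BT}. Theorem \ref{thm:coupled} needs in addition the polynomial bounds of Manners \cite{Man1,Man2} in the true complexity problem of Gowers and Wolf \cite{GW}, which is the source of (A2).

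\subsection{Discussion}

\paragraph{H\'enon maps:}
Theorem \ref{thm:register} assumes that $f$ is nonlinear. In dimension two, the case $F(x,y)=(y,x+g(y))$ with $g\in\bZ[y]$ of degree at least $2$ reduces to known results. Conjugating the unit translations by $F^{\pm1}$ gives, up to translations, the shears $(x-g(y+1)+g(y),y)$ and $(x,y+g(x+1)-g(x))$. Repeated commutators with translations then give $(x+ky,y)$ and $(x,y+kx)$ for some integer $k\neq0$. These generate a non-amenable group $\Gamma\subset\mathrm{SL}_2(\bZ)$, so the pair $(\Gamma\ltimes\bZ^2,\bZ^2)$ has relative property (T) \cite{Burger}. Inequality \eqref{eq:poincare} below follows, in this case for every modulus. We know of no such linear subgroup when $f$ is nonlinear.

\paragraph{What is not covered:}
The interaction is essential to our proof, which does not apply to $d=1$. Condition (A2) excludes the $2\times2$ matrices without a zero entry. We expect that it can be removed, but this seems to require quadratic Fourier analysis with polynomial bounds. We do not treat composite moduli, we do not compute the constants, and we do not prove cutoff.

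\paragraph{Organization of the paper}
Section \ref{section:mixing} reduces all the results to a Poincar\'e inequality. Section \ref{section:sets} contains the main arguments, which describe almost invariant sets. They are applied to shift registers in Section \ref{section:register} and to coupled maps in Section \ref{section:coupled}. Section \ref{section:generic} proves the algebraic statement on which Section \ref{section:sets} relies, and can be read on its own.

\section{From expansion to mixing: proofs of Theorems \ref{thm:register}--\ref{thm:coupled}}\label{section:mixing}

For $t\in\bZ$ and $b\in\bZ^d$, let
\[
\tau_{t,b}(x):=F^{-t}\bigl(F^t(x)+b\bigr).
\]
This is the translation by $b$ in the coordinates $F^t(x)$. In this section, norms and means of functions on $\Fp^d$ are taken with respect to $U$.

\begin{prop}\label{prop:poincare}
Fix $d,D\geq2$ and let $\cF$ be one of the following classes of maps:
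\begin{enumerate}[label=(\roman*)]
\item the shift registers \eqref{eq:register}, over all primes, with $f,g$ as in Theorem \ref{thm:register};
\item the coupled maps \eqref{eq:coupled} with a fixed admissible $A$, over all primes not dividing $\det A$, with the $f_i$ as in Theorem \ref{thm:coupled}.
\end{enumerate}
There exist $m$ and $C$ such that for all $F\in\cF$ and all $\phi:\Fp^d\to\bC$,
\begin{equation}\label{eq:poincare}
\norm{\phi-\bE\phi}\leq C\max_{\abs{t}\leq m,\ e}\norm{\phi\circ\tau_{t,e}-\phi},
\end{equation}
where $e$ runs over the standard basis of $\bZ^d$.
\end{prop}

Composing $\phi$ with a power of $F$ shows that the range $\abs t\leq m$ can be replaced by any $2m+1$ consecutive integers.

\begin{proof}[Proof of Theorems \ref{thm:register} and \ref{thm:coupled}]
We may assume that $0\in\supp\mu$. Indeed, for $b\in\supp\mu$ we can replace $B_t$ by $B_t-b$ and $F$ by $F+b$. If $F$ is in class (ii), so is $F+b$. If $F$ is in class (i), then $F+b$ is conjugate by a translation to a map in class (i).

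Let $Q_t\psi$ be the average of $\psi\circ\tau_{t,b}$ over $b$ with law $\mu$. Since $X_r=F^r\circ\tau_{r,B_r}\circ\dots\circ\tau_{1,B_1}(X_0)$, we have
\[
P^r\phi=Q_1\cdots Q_r\psi,\qquad \psi:=\phi\circ F^r.
\]
Take $r=2m+d$, and let $\phi$ have mean zero and norm one. Write $\norm{P^r\phi}^2=1-\delta$ and $\psi_t:=Q_{t+1}\cdots Q_r\psi$. The $Q_t$ are contractions, so for $1\leq t\leq r$
\[
\sum_b\mu(b)\norm{\psi_t\circ\tau_{t,b}-\psi_{t-1}}^2=\norm{\psi_t}^2-\norm{\psi_{t-1}}^2\leq\delta .
\]
The terms $b=0$ show that each $\psi_t$ is within $O(\sqrt\delta)$ of $\psi$. The other terms then give
\begin{equation}\label{eq:almost}
\norm{\psi\circ\tau_{t,b}-\psi}=O(\sqrt\delta),\qquad 1\leq t\leq r,
\end{equation}
for $b\in\supp\mu$, and hence for each fixed $b\in H$. In particular \eqref{eq:almost} holds for the vectors $\gamma e$. The map $x\mapsto\gamma^{-1}F(\gamma x)$ belongs to the same class as $F$. Applying Proposition \ref{prop:poincare} to it and to $x\mapsto\psi(\gamma x)$, we get $1=O(\sqrt\delta)$.

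Thus $P^r$ has norm at most $1-c$ on functions of mean zero, with $c>0$ independent of $p$ and $F$. For every $E\subseteq\Fp^d$ we conclude that
\[
\abs{P^t(x,E)-U(E)}\leq p^{d/2}\norm{P^t(\one_E-U(E))}\leq p^{d/2}(1-c)^{\lfloor t/r\rfloor}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recursion}]
For large $p$ the map $F$ is in class (i), with $g=\sum a_ix_i$. Write $F^t(x)=(x_t,\dots,x_{t+d-1})$ and let $e_*$ be the last basis vector. For $0\leq l<d$, the map $\tau_{t-l,e_*}$ fixes $x_{t-l},\dots,x_{t+d-l-2}$ and adds $1$ to $x_{t+d-l-1}$. When the next $l$ terms are computed, $f$ is only evaluated at $x_{t-l},\dots,x_{t-1}$, which have not changed. Therefore
\begin{equation}\label{eq:basis}
\tau_{t-l,e_*}=\tau_{t,v_l},\qquad v_l=(0,\dots,0,1,*,\dots,*),
\end{equation}
where the $l$ stars are integers depending only on the $a_i$. The vectors $v_0,\dots,v_{d-1}$ form a basis of $\bZ^d$.

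After adding a constant to $f$, we may assume that $\epsilon_t$ takes the value $0$ and a value $\gamma\neq0$ with positive probability. The previous proof gives \eqref{eq:almost} for $b=\gamma e_*$. By \eqref{eq:basis} it then holds for all the vectors $\gamma e$ when $d\leq t\leq r$. This range contains $2m+1$ integers, and we finish as before.
\end{proof}

Corollary \ref{cor:expander} follows from \eqref{eq:poincare} with $\phi=\one_S$, since each $\tau_{t,e}$ with $\abs t\leq m$ is a word of bounded length in the generators. For its last assertion use \eqref{eq:basis}.

\section{The structure of almost invariant sets}\label{section:sets}

\paragraph{Main idea of the proof.}
If Proposition \ref{prop:poincare} fails, there is a set $S$ which is almost invariant under translations in many successive coordinate systems. Consider a coordinate $x$ to which $f$ is about to be applied. Then $S$ is almost invariant both under adding $1$ to $x$ and under adding $1$ to $f(x)$. Adding any $a<L$ costs little more, and does not raise the degree. So words of length $k$ in these moves have degree $D^{O(k)}$, whereas their number grows like a power of $L^k$. Counting closed paths, we deduce that $\one_S$, seen as a matrix with rows indexed by $x$, is close to a matrix of rank $\abs S^{o(1)}$. Thus $S$ resembles a product set both before and after an interaction. If $S$ is sparse, this contradicts a sum-product theorem. If $S$ is dense, it forces $\one_S$ to be governed by few Fourier coefficients, which is incompatible with Weil's bound.

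\bigskip

We use Weil's bound \cite{Weil} in the following form: if $h\in\Fp[x]$ has degree between $1$ and $p-1$, then $\abs{\sum_{x}e^{2i\pi h(x)/p}}\leq(\deg h-1)\sqrt p$.

\subsection{Low rank}

In this subsection norms are taken with respect to counting measure. Let $\Omega$ be an algebraic closure of the field of rational functions $\Fp(X)$. Let $\bK\subset\Omega$ be the algebraic closure of $\Fp$, and $\Omega':=\Omega\smallsetminus\bK$. Given $f\in\Fp[x]$ nonconstant and $L\leq p$, the formulas
\[
T\phi(u):=\phi(f(u)),\qquad R\phi(u):=\frac1L\sum_{a=0}^{L-1}\phi(u+a)
\]
define operators on $\ell^2(\Fp)$ as well as on $\ell^2(\Omega')$. The following is proved in Section \ref{section:generic}.

\begin{prop}\label{prop:generic}
If $2\leq\deg f\leq D<p$, then $\norm{RTR}^2\leq20D^6/L$ on $\ell^2(\Omega')$.
\end{prop}

\begin{prop}\label{prop:lowrank}
For all $D\geq2$ and $\epsilon>0$ there exist $\delta,C>0$ such that the following holds. Let $f$ be a permutation polynomial of $\Fp$ with $2\leq\deg f\leq D$, let $W$ be a finite set, and let $S\subseteq\Fp\times W$ have $n\geq1$ elements. Suppose that $\abs{\tau(S)\triangle S}\leq\delta n$ when $\tau$ is either of the maps
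\[
(x,w)\mapsto(x+1,w),\qquad(x,w)\mapsto\bigl(f^{-1}(f(x)+1),w\bigr).
\]
Then there is an $\Fp\times W$ matrix $\Phi$ of rank at most $Cn^\epsilon$ with $\HS{\one_S-\Phi}\leq\epsilon\sqrt n$.
\end{prop}

\begin{proof}
Choose $L$ so large that $\kappa:=L/(20D^6)\geq(2D)^{1/\epsilon}$. If $p<L$ we can take $\Phi=\one_S$, so assume $p\geq L$. On $\Fp$ as on $\Omega'$, the operator $M:=(RTR)(RTR)^*$ has entries
\[
M(x,x')=\bP\bigl(f(x+a)+b=f(x'+a')+b'\bigr),
\]
where $a,b,a',b'$ are independent and uniform in $\{0,\dots,L-1\}$. Hence $M^k(x,x)$ is the expected number of solutions with $x_0=x$ of the random system
\begin{equation}\label{eq:cycle}
f(x_{i}+a_i)+b_i=f(x_{i+1}+a_i')+b_i',\qquad i\in\bZ/k\bZ.
\end{equation}

If \eqref{eq:cycle} has finitely many solutions in $\bK^k$, it has at most $D^k$ by B\'ezout's inequality. Otherwise its solutions contain an irreducible curve. The function $x_0$ is not constant on this curve, since it determines the other coordinates up to finitely many choices. Embedding the function field of the curve in $\Omega$, we get a solution with $x_0=X$, all of whose coordinates lie in $\Omega'$. The probability of this event is at most the entry $M^k(X,X)$ computed on $\Omega'$. By Proposition \ref{prop:generic} this entry is at most $\kappa^{-k}$.

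Now work on $\Fp$. Since $f$ is a bijection, \eqref{eq:cycle} has at most one solution with given $x_0$. Let $Y$ be the projection of $S$ to $\Fp$ and $M_Y:=\one_YM\one_Y$. The eigenvalues of $M_Y$ lie in $[0,1]$, and
\[
\tr M_Y^k\leq\sum_{x\in Y}M^k(x,x)\leq D^k+n\kappa^{-k}.
\]
Let $\Pi$ be the projection onto the eigenvectors of $M_Y$ with eigenvalue at least $1/2$. Taking $k=1+\lfloor\log n/\log\kappa\rfloor$ we find that $\Pi$ has rank at most $2(2D)^k\leq4Dn^\epsilon$.

Let $\phi_w:=\one_S(\cdot,w)$. The operator $T$ is unitary on $\ell^2(\Fp)$, and
\[
\norm{R^*T^*R^*\phi_w-T^*\phi_w}\leq\norm{R^*\phi_w-\phi_w}+\norm{R^*T^*\phi_w-T^*\phi_w}.
\]
By assumption, each term on the right has $\ell^2$ norm at most $L\sqrt{\delta n}$ as a function of $w$. As $\phi_w$ is supported on $Y$, the Cauchy--Schwarz inequality gives
\[
\sum_w\norm{\phi_w-\Pi\phi_w}^2\leq2\sum_w\Bigl(\norm{\phi_w}^2-\norm{R^*T^*R^*\phi_w}^2\Bigr)\leq8L\sqrt\delta\,n.
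\]
So the matrix $\Phi$ with columns $\Pi\phi_w$ works once $8L\sqrt\delta\leq\epsilon^2$.
\end{proof}

\subsection{Independence of coordinates}\label{subsec:setting}

Suppose that Proposition \ref{prop:poincare} fails for some class of maps. Apply Cheeger's inequality \cite[Thm 13.10]{LP} to the graphs generated by the $\tau_{t,e}$ with $\abs t\leq m$, and let $m\to\infty$. We obtain a sequence of primes $p$, maps $F$ in the class, and sets $S\subset\Fp^d$ of size $n$, with $0<n\leq p^d/2$ and
\begin{equation}\label{eq:invariant}
\abs{\tau_{t,b}(S)\triangle S}=o(n)\qquad\text{for every fixed }t\in\bZ,\ b\in\bZ^d.
\end{equation}
We fix such a sequence until the end of Section \ref{section:coupled}, and pass to subsequences freely. Translations act transitively, so $n\to\infty$, and therefore $p\to\infty$. Put
\[
N:=n^{1/d}.
\]

We write $\alpha\lessapprox\beta$ if $\alpha\leq n^{o(1)}\beta$, and $\alpha\approx\beta$ if $\alpha\lessapprox\beta\lessapprox\alpha$. Functions on $S$ are regarded as random variables, by choosing a uniform point of $S$. For random quantities the same notation means that the inequality holds with probability $1-o(1)$, the factor $n^{o(1)}$ being deterministic.

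For a function $\xi$ on $S$, define the random variable
\[
q(\xi)(x):=\frac1n\abs{\{x'\in S:\xi(x')=\xi(x)\}},
\]
and let $q(\xi\mid\zeta):=q(\xi,\zeta)/q(\zeta)$. If $\zeta'$ is a function of $\zeta$, the ratio $q(\xi\mid\zeta')/q(\xi\mid\zeta)$ has mean at most $1$. Markov's inequality gives
\begin{equation}\label{eq:monotone}
q(\xi\mid\zeta')\lessapprox q(\xi\mid\zeta),\qquad\text{and in particular}\qquad q(\xi)q(\zeta)\lessapprox q(\xi,\zeta).
\end{equation}

Let $(\xi,\zeta)$ be a bijection from $\Fp^d$ to $\Fp\times\Fp^{d-1}$. We say that $S$ has \emph{low rank} for $(\xi,\zeta)$ if in these coordinates $\one_S$ is at Hilbert--Schmidt distance $o(\sqrt n)$ from a matrix of rank $n^{o(1)}$. Letting $\epsilon$ tend slowly to $0$ in Proposition \ref{prop:lowrank}, we see that this holds as soon as $S$ is invariant, up to $o(n)$ points, under adding $1$ to $\xi$ and under adding $1$ to $f(\xi)$, with $\zeta$ fixed.

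\begin{lem}\label{lem:independence}
If $S$ has low rank for $(\xi,\zeta)$, then $q(\xi\mid\zeta')\approx q(\xi)$ for every function $\zeta'$ of $\zeta$.
\end{lem}

\begin{proof}
Let $\Phi$ be an approximation of rank $K\lessapprox1$. Let $r_i$ and $c_j$ be the numbers of points of $S$ in row $i$ and in column $j$. Put $\lambda:=n/(K\log n)$ and $S':=\{(i,j)\in S:r_ic_j\leq\lambda\}$. For unit vectors $u,v$,
\[
\sum_{(i,j)\in S'}\abs{u_iv_j}\leq\sqrt\lambda\sum_{(i,j)\in S}\frac{\abs{u_i}}{\sqrt{r_i}}\frac{\abs{v_j}}{\sqrt{c_j}}\leq\sqrt\lambda .
\]
So $\one_{S'}$ has operator norm at most $\sqrt\lambda$, and
\[
\abs{S'}=\langle\one_{S'},\one_S\rangle\leq\sqrt{\lambda K}\,\HS{\Phi}+o(n)=o(n).
\]
Thus $q(\xi)q(\zeta)\gtrapprox1/n=q(\xi,\zeta)$, that is, $q(\xi\mid\zeta)\lessapprox q(\xi)$. We conclude by \eqref{eq:monotone}, which gives $q(\xi)\lessapprox q(\xi\mid\zeta')\lessapprox q(\xi\mid\zeta)$.
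\end{proof}

\subsection{Sparse sets}

For $Z,Z'\subseteq\Fp$, let $\En(Z,Z')$ be the number of solutions of $z_1+z_1'=z_2+z_2'$ with $z_i\in Z$ and $z_i'\in Z'$. Let $\En(Z):=\En(Z,Z)$. We need two results of additive combinatorics.
\begin{itemize}
\item The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV}: if $\En(Z)\geq\abs Z^3/K$ with $K\geq2$, there is $Z'\subseteq Z$ with $\abs{Z'}\geq K^{-O(1)}\abs Z$ and $\abs{Z'+Z'}\leq K^{O(1)}\abs Z$.
\item The theorem of Bukh and Tsimerman \cite[Thm 1]{BT}: for each $k\geq2$ there is $\eta>0$ such that, for $p$ large, every $h\in\Fp[x]$ of degree $k$ and every $Z\subset\Fp$ with $\abs Z\leq\sqrt p$ satisfy
\begin{equation}\label{eq:BT}
\abs{Z+Z}+\abs{h(Z)+h(Z)}\geq\eta\abs Z^{1+\eta}.
\end{equation}
\end{itemize}

\begin{Def}
A function $\xi:S\to\Fp$ is \emph{structured} if there is $S_0\subseteq S$ with $\abs{S_0}=(1-o(1))n$ and $\abs{\xi(S_0)}\lessapprox N$, such that $\En(\xi(S'))\gtrapprox N^3$ whenever $S'\subseteq S_0$ and $\abs{S'}\gtrapprox n$.
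\end{Def}

\begin{lem}\label{lem:structured}
Let $\xi_0,\xi_1,\xi_2:S\to\Fp$ satisfy $\xi_0=\xi_1+\xi_2$, and let $w$ be a function on $S$. Suppose that
\[
q(\xi_0),\ q(\xi_1),\ q(\xi_2\mid w)\gtrapprox N^{-1}\qquad\text{and}\qquad q(\xi_1,\xi_2\mid w)\lessapprox N^{-2}.
\]
Then $\xi_0$ and $\xi_1$ are structured.
\end{lem}

\begin{proof}
Let $S_0$ be the set on which the four inequalities hold. On $S_0$, both $\xi_0$ and $\xi_1$ take $\lessapprox N$ values. Let $S'\subseteq S_0$ with $\abs{S'}\gtrapprox n$, and choose a value $w_0$ with $\bP(S'\mid w=w_0)\gtrapprox1$. The sets $Z_0:=\xi_0(S')$, $Z_1:=\xi_1(S')$ and $Z_2:=\xi_2(S'\cap\{w=w_0\})$ have size $\lessapprox N$. The pair $(\xi_1,\xi_2)$ takes $\gtrapprox N^2$ values on $S'\cap\{w=w_0\}$. So the equation $z_0=z_1+z_2$ has $\gtrapprox N^2$ solutions with $z_i\in Z_i$. Two applications of Cauchy--Schwarz give
\[
N^3\lessapprox\En(Z_1,Z_2)\leq\sqrt{\En(Z_1)\En(Z_2)}.
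\]
Since $\En(Z_2)\leq\abs{Z_2}^3$, we get $\En(Z_1)\gtrapprox N^3$. The equation $z_1=z_0-z_2$ gives the same for $Z_0$.
\end{proof}

\begin{lem}\label{lem:sumproduct}
Let $h$ be a permutation polynomial of bounded degree, with $\deg h\geq2$. If $\xi$ and $h(\xi)$ are both structured, then $N\approx p$.
\end{lem}

\begin{proof}
Take a set $S_0$ which works for both functions. Remove from $S_0$ the fibres of $\xi$ which are smaller than half the average. This leaves a set $S'$ with $\abs{S'}\geq\abs{S_0}/2$, in which each nonempty fibre has $\gtrapprox n/N$ points. By the Balog--Szemer\'edi--Gowers theorem, $\xi(S')$ contains a set $Z'$ with $\abs{Z'}\gtrapprox N$ and $\abs{Z'+Z'}\lessapprox N$. The set $S'\cap\{\xi\in Z'\}$ has $\gtrapprox n$ points, so $\En(h(Z'))\gtrapprox N^3$. A second application gives $Z\subseteq Z'$ with
\[
\abs Z\approx\abs{Z+Z}\approx\abs{h(Z)+h(Z)}\approx N.
\]

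Let $E:=Z\times h(Z)$ and $E':=E+E$, two subsets of $\Fp^2$ of size $\approx N^2$. As in \cite{Vu}, count the pairs $(v,v')\in E\times E'$ such that $v'-v$ lies on the graph of $h$. There are at least $\abs Z^3$ of them. By Weil's bound, every nontrivial character of $\Fp^2$ has sum $O(\sqrt p)$ over this graph. Fourier inversion and Parseval's identity therefore give
\[
\abs Z^3\leq\frac{\abs E\abs{E'}}{p}+O\Bigl(\sqrt{p\abs E\abs{E'}}\Bigr).
\]
So along a subsequence either $N\approx p$ or $N\lessapprox\sqrt p$. In the second case, apply \eqref{eq:BT} to a subset of $Z$ of size $\min(\abs Z,\lfloor\sqrt p\rfloor)\approx N$. This gives $N^{1+\eta}\lessapprox N$, which is false since $N=n^{1/d}$.
\end{proof}

\subsection{Dense sets}\label{subsec:dense}

Suppose now that $N\approx p$. In this subsection, and in its applications, means, inner products and $L^2$ norms are taken with respect to uniform probability measures on $\Fp$ and its powers. Put $\phi:=\one_S$, so that $\norm\phi\approx1$. We write $\psi\simeq\psi'$ if $\norm{\psi-\psi'}=o(\norm\phi)$. Since $n\leq p^d/2$, we have $\norm{\phi-\bE\phi}^2\geq\norm\phi^2/2$. To reach a contradiction it is thus enough to prove that
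\begin{equation}\label{eq:goal}
\phi\simeq\bE\phi.
\end{equation}

If $S$ has low rank for $(\xi,\zeta)$, then
\begin{equation}\label{eq:svd}
\phi\simeq\sum_{s\leq K}\sigma_s\,\alpha_s(\xi)\,\beta_s(\zeta),\qquad K,\ \max_s\norm{\alpha_s}_\infty,\ \max_s\norm{\beta_s}_\infty\lessapprox1,
\end{equation}
where the sum is a truncation of the singular value decomposition of $\phi$. In particular $(\alpha_s)$ and $(\beta_s)$ are real orthonormal families and $0<\sigma_s\leq1$. Indeed, the best approximation of rank $K$ is such a truncation. We may discard its terms with $\sigma_s<\norm\phi/(K\log n)$. The remaining singular functions are bounded by $1/\sigma_s\lessapprox 1$, because $\abs\phi\leq1$.

Let $\chi_a(z):=e^{2i\pi az/p}$ and $\hat u(a):=\langle u,\chi_a\rangle$.

\begin{lem}\label{lem:dense}
Let $(z,\zeta)$ be a bijection from $\Fp^d$ to $\Fp\times\Fp^{d-1}$. Let $f$ be a permutation polynomial with $2\leq\deg f\leq D$, and suppose that $S$ is invariant, up to $o(n)$ points, under adding $1$ to $f^{-1}(z)$ with $\zeta$ fixed. Suppose also that
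\[
\phi\simeq\sum_{s\leq K}\theta_s(z)\beta_s(\zeta),
\]
where $K\lessapprox1$, the $\beta_s$ are orthonormal, $\norm{\theta_s}_\infty\leq K$, and for some fixed $c\in(0,1]$
\begin{equation}\label{eq:control}
\abs{\langle u,\theta_s\rangle}\leq K\bigl(\norm{\hat u}_\infty+1/p\bigr)^c\qquad\text{whenever }\norm u_\infty\leq1.
\end{equation}
Then $\phi\simeq\bE[\phi\mid\zeta]$.
\end{lem}

\begin{proof}
Let $V(z):=f(f^{-1}(z)+1)$. The centred functions $\theta_s':=\theta_s-\bE\theta_s$ satisfy the same bounds with $2K$ in place of $K$. For $a\neq0$ and any $b$, the polynomial $af(x)-bf(x+1)$ is nonconstant, because $2\leq\deg f<p$. By Weil's bound, all Fourier coefficients of $\chi_a\circ V^{-1}$ are then $O(p^{-1/2})$. So \eqref{eq:control} gives
\[
\abs{\langle\theta_s'\circ V,\chi_a\rangle}=\abs{\langle\theta'_s,\chi_a\circ V^{-1}\rangle}\lessapprox p^{-c/2}.
\]
For $a=0$ the left side vanishes. We can therefore apply \eqref{eq:control} again, with $u=\theta_s'\circ V/(2K)$, to get $\abs{\langle\theta_s'\circ V,\theta_s'\rangle}\lessapprox p^{-c^2/2}$, uniformly in $s$.

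Let $\psi:=\sum_s\theta'_s(z)\beta_s(\zeta)$, so that $\psi\simeq\phi-\bE[\phi\mid\zeta]$. Letting $V$ act on the coordinate $z$, we have shown that
\[
\langle\psi\circ V,\psi\rangle=\sum_s\langle\theta_s'\circ V,\theta_s'\rangle=o(\norm\phi^2).
\]
But $\psi\circ V\simeq\psi$ by the invariance of $S$. Hence $\norm\psi=o(\norm\phi)$.
\end{proof}

\section{Shift registers: proof of Proposition \ref{prop:poincare} (i)}\label{section:register}

Define functions $x_t$ on $\Fp^d$, for $t\in\bZ$, by $F^t(x)=(x_t,\dots,x_{t+d-1})$. Any $d$ consecutive ones form a coordinate system, and
\begin{equation}\label{eq:recursion}
x_{t+d}=f(x_t)+g(x_{t+1},\dots,x_{t+d-1}).
\end{equation}
Let $J\subseteq\{1,\dots,d-1\}$ be the nonempty set of indices of the variables which occur in $g$.

We may assume that $d$ and the elements of $J$ have greatest common divisor $k=1$. Indeed, if $k>1$, the $k$ subsequences $(x_{r+ks})_{s\in\bZ}$ satisfy separate recursions of the same type, of order $d/k\geq2$, for which this divisor is $1$. The state space is the product of the $k$ corresponding state spaces. Each map $\tau_{s,e}$ of a factor is one of the maps $\tau_{t,e'}$ of the product, with $\abs t\leq k(\abs s+1)$. The mean $\bE\phi$ is obtained by averaging over one factor at a time. So \eqref{eq:poincare} for the factors implies \eqref{eq:poincare} for the product.

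Suppose now that the proposition fails, and take a sequence as in Section \ref{subsec:setting}, with $J$ constant.

\paragraph{All coordinates have the same scale.}
By \eqref{eq:recursion}, adding $1$ to $x_{t+d}$ while fixing $x_{t+1},\dots,x_{t+d-1}$ is the same as adding $1$ to $f(x_t)$. So \eqref{eq:invariant} and Proposition \ref{prop:lowrank} show that
\begin{equation}\label{eq:lowrank_register}
S\text{ has low rank for }\bigl(x_t,(x_{t+1},\dots,x_{t+d-1})\bigr),\quad\text{for every fixed }t.
\end{equation}
Put $q_t:=q(x_t)$. Lemma \ref{lem:independence} gives
\begin{equation}\label{eq:product}
\frac1n=\prod_{i=0}^{d-1}q(x_{t+i}\mid x_{t+i+1},\dots,x_{t+d-1})\approx q_tq_{t+1}\cdots q_{t+d-1}.
\end{equation}
Comparing $t$ and $t+1$, we get $q_{t+d}\approx q_t$.

Let $j\in J$ and $w:=(x_{t+i})_{0<i<d,\ i\neq j}$. Call $w$ degenerate if it is a zero of the leading coefficient of $g$, viewed as a polynomial in its $j$-th variable. This happens with probability $o(1)$. Indeed, for fixed $L$, translating $(x_t,\dots,x_{t+d-1})$ by a uniform element of $\{1,\dots,L\}^d$ changes its law by $o(1)$, because of \eqref{eq:invariant}. After this translation the probability is at most $D/L$, by the Schwartz--Zippel lemma.

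If $w$ is not degenerate, then $(x_t,x_{t+d},w)$ leaves at most $D$ choices for $x_{t+j}$. With \eqref{eq:monotone} this gives
\begin{equation}\label{eq:exchange}
q_t\,q_{t+d}\prod_{0<i<d,\ i\neq j}q_{t+i}\lessapprox q(x_t,x_{t+d},w)\lessapprox\frac1n.
\end{equation}
Dividing by \eqref{eq:product}, we obtain $q_t\approx q_{t+d}\lessapprox q_{t+j}$. Iterating, $q_t\lessapprox q_{t+j}\lessapprox\dots\lessapprox q_{t+dj}\approx q_t$. So $q_{t+j}\approx q_t$ for all $j\in J\cup\{d\}$. These integers generate $\bZ$, and \eqref{eq:product} yields
\[
q_t\approx1/N\qquad\text{for every fixed }t.
\]

\paragraph{The set is dense.}
Keep $j$ and $w$ as above. We apply Lemma \ref{lem:structured} with $\xi_0=x_{t+d}$, $\xi_1=f(x_t)$ and $\xi_2=g(x_{t+1},\dots,x_{t+d-1})$. We have $q(\xi_2\mid w)\geq q(x_{t+j}\mid w)\gtrapprox1/N$. Also $q(w)\gtrapprox N^{2-d}$ by \eqref{eq:monotone}, so that $q(\xi_1,\xi_2\mid w)\lessapprox N^{-2}$ by \eqref{eq:exchange}. Hence $x_{t+d}$ and $f(x_t)$ are structured for every fixed $t$. In particular $x_0$ and $f(x_0)$ are structured, and Lemma \ref{lem:sumproduct} gives $N\approx p$.

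\paragraph{Conclusion.}
We now use the notation of Section \ref{subsec:dense}. Take $t=0$ and $j=\min J$, and write $z=f(x_0)$, $y=x_j$ and $\zeta=(y,w)$. Then $x_d=z+g(y,w)$. By the choice of $j$, the recursion computes each of $x_{d+1},\dots,x_{d+j-1}$ from earlier terms other than $x_0$ and $x_j$. So $(x_{j+1},\dots,x_{j+d-1})$ is a function of $(x_d,w)$. By \eqref{eq:lowrank_register} at time $j$ and \eqref{eq:svd},
\[
\phi\simeq\phi':=\sum_{r}\sigma_r\,\alpha_r(y)\,\omega_r\bigl(z+g(y,w),w\bigr),
\]
where the number of terms and the sup norms of all the functions are $\lessapprox1$.

Next, apply \eqref{eq:svd} to \eqref{eq:lowrank_register} at time $0$, and let $\beta_s(\zeta)$ be the resulting orthonormal functions. The orthogonal projection $\Pi$ onto the space of all sums $\sum_s\theta_s(z)\beta_s(\zeta)$ satisfies $\Pi\phi\simeq\phi$. Therefore
\[
\phi\simeq\Pi\phi'=\sum_s\theta_s(z)\beta_s(\zeta),\qquad\theta_s:=\bE[\phi'\beta_s\mid z],
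\]
and $\norm{\theta_s}_\infty\lessapprox1$.

Let us check \eqref{eq:control}. If $\norm u_\infty\leq1$, then $\langle u,\theta_s\rangle$ is a sum of $\lessapprox1$ terms of the form
\[
\bE_w\,\bE_{z,y}\ u(z)\,\alpha(y,w)\,\omega\bigl(z+g(y,w),w\bigr),\qquad\norm\alpha_\infty,\norm\omega_\infty\lessapprox1.
\]
The proportion of degenerate $w$ is at most $D/p$. For any other $w$, put $\tilde\alpha(v):=\sum_{y:g(y,w)=v}\alpha(y,w)$, which is bounded by $D\norm\alpha_\infty$. The inner mean is $\bE_{z,v}\,u(z)\tilde\alpha(v)\omega(z+v,w)$. By Fourier inversion and Parseval's identity, its modulus is at most $\norm{\hat u}_\infty\norm{\tilde\alpha}\norm{\omega(\cdot,w)}$. This proves \eqref{eq:control} with $c=1$, for a suitable $K\lessapprox1$.

The set $S$ is almost invariant under adding $1$ to $x_0=f^{-1}(z)$, so Lemma \ref{lem:dense} applies. The same argument works at every fixed time $t$, and gives
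\[
\phi\simeq\bE[\phi\mid x_{t+1},\dots,x_{t+d-1}].
\]
For $0\leq t<d$, this conditional expectation takes functions of $(x_t,\dots,x_{d-1})$ to functions of $(x_{t+1},\dots,x_{d-1})$. Applying it successively for $t=0,\dots,d-1$, we obtain \eqref{eq:goal}. This contradiction completes the proof. \qed

\section{Coupled maps: proof of Proposition \ref{prop:poincare} (ii)}\label{section:coupled}

We need the complexity one case of the main theorem of Manners \cite{Man2}. It is stated there with the Gowers norm $\norm u_{U^2}$, which is at most $\norm{\hat u}_\infty^{1/2}$ when $\abs u\leq1$.

\begin{prop}[Manners \cite{Man2}]\label{prop:manners}
Let $\ell_1,\dots,\ell_k$ be linear forms in $d$ variables with integer coefficients, whose squares are linearly independent over $\bQ$. There exists $c>0$ such that for all large primes $p$ and all $u_1,\dots,u_k:\Fp\to\bC$ bounded by $1$,
\[
\Bigl|\bE_{z\in\Fp^d}\prod_{i=1}^ku_i(\ell_i(z))\Bigr|\leq\min_i\norm{\hat u_i}_\infty^c .
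\]
\end{prop}

Take again a sequence as in Section \ref{subsec:setting}. Write $x^t=F^t(x)$ and $z^t_i=f_i(x^t_i)$, so that $x^{t+1}=Az^t$. Adding $1$ to $z_i^t$ translates $x^{t+1}$ by the $i$-th column of $A$. By \eqref{eq:invariant} and Proposition \ref{prop:lowrank}, $S$ has low rank for $(x^t_i,(x^t_l)_{l\neq i})$, for all fixed $t$ and $i$.

\paragraph{All coordinates have the same scale.}
As in \eqref{eq:product}, we have $\prod_iq(x^t_i)\approx1/n$. If $A_{ij}\neq0$, then $x^{t+1}_i$ and $(x^t_l)_{l\neq j}$ determine the point. So \eqref{eq:monotone} gives $q(x^{t+1}_i)\lessapprox q(x^t_j)$. By (A1), $q(x_i^{t+r})\lessapprox q(x^t_j)$ for all $i,j$. Taking the product over $i$, we find $q(x^t_j)\gtrapprox1/N$ for all $j$. Since the product of these quantities is $\approx N^{-d}$, each of them is $\approx1/N$.

\paragraph{The set is dense.}
Call an index $i$ \emph{mixing} if row $i$ of $A$ has at least two nonzero entries. Such an index exists: otherwise the graph of $A$ would be that of a permutation, contrary to (A1). Let $i$ be mixing, with $A_{ij}\neq0$ and $A_{ij'}\neq0$ for some $j\neq j'$. Lemma \ref{lem:structured} applies to $\xi_0=x^{t+1}_i$, $\xi_1=A_{ij}z^t_j$, $\xi_2=\xi_0-\xi_1$ and $w=(z^t_l)_{l\neq j,j'}$, exactly as in Section \ref{section:register}. So $x^{t+1}_i$ and $z^t_j$ are structured.

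Choose a shortest path $i_0\to\dots\to i_k$, with $k\geq1$, whose two ends are mixing. They may coincide. By (A1) such a path exists, and $k\leq d$. Both $x^0_{i_0}$ and $z^{k-1}_{i_{k-1}}$ are structured. The intermediate indices are not mixing, so $z^{k-1}_{i_{k-1}}=h(x^0_{i_0})$, where $h$ is a composition of $k$ of the $f_i$ and of nonzero dilations. As $2\leq\deg h\leq D^d$, Lemma \ref{lem:sumproduct} gives $N\approx p$.

\paragraph{Conclusion.}
Apply \eqref{eq:svd} with $\xi=x^t_i$. Let $\Pi_{t,i}$ be the operator which, in the variable $x^t_i$, projects onto the span of the resulting $\alpha_s$. Then $\Pi_{t,i}\phi\simeq\phi$, and the $\Pi_{t,i}$ commute for fixed $t$. Hence
\[
\phi\simeq\phi':=\Pi_{t+1,1}\cdots\Pi_{t+1,d}\,\phi .
\]
The function $\phi'$ is a sum of $\lessapprox1$ products $\prod_i\alpha_i((Az^t)_i)$, with $\norm{\alpha_i}_\infty\lessapprox1$.

Let $J$ be the set of $j$ for which $z_j$ is proportional to one of the forms $(Az)_i$, and take $j\notin J$. Then
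\[
\phi\simeq\Bigl(\prod_{l\neq j}\Pi_{t,l}\Bigr)\phi'=\sum_s\theta_s(z^t_j)\,\beta_s,\qquad\theta_s=\bE[\phi'\beta_s\mid z_j^t].
\]
Here the $\beta_s$ are $\lessapprox1$ orthonormal functions, each a product over $l\neq j$ of functions of $z^t_l$ with sup norm $\lessapprox1$. So $\norm{\theta_s}_\infty\lessapprox1$. Moreover $\langle u,\theta_s\rangle$ is a sum of $\lessapprox1$ multilinear averages over the forms listed in (A2), in each of which the function attached to $z_j$ is $u$. Proposition \ref{prop:manners} gives \eqref{eq:control}. By Lemma \ref{lem:dense}, averaging over $x_j^t$ changes $\phi$ by $o(\norm\phi)$. Doing this for all $j\notin J$, we get
\begin{equation}\label{eq:onlyJ}
\phi\simeq\bE\bigl[\phi\mid(x^t_j)_{j\in J}\bigr]\qquad\text{for every fixed }t.
\end{equation}

For $j\in J$, let $\pi(j)$ be the unique index such that $(Az)_{\pi(j)}$ is proportional to $z_j$. Then $x^t_j$ and $x^{t+1}_{\pi(j)}$ determine each other. The partial map $\pi$ has no cycle. Indeed, no arrow of the graph of $A$ could enter such a cycle from outside. By (A1) the cycle would contain every index, and none would be mixing.

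Suppose that $\phi\simeq\bE[\phi\mid(x_j^t)_{j\in I}]$ for some $I\subseteq J$. By \eqref{eq:onlyJ} at time $t+1$, the same holds at time $t+1$ with $\pi(I)\cap J$ in place of $I$. Starting from $I=J$, we reach the empty set in at most $d$ steps. This is \eqref{eq:goal}, and the proof is complete. \qed

\section{Generic points: proof of Proposition \ref{prop:generic}}\label{section:generic}

Throughout this section $f$ is a polynomial with $2\leq\deg f\leq D<p$, not necessarily a permutation, and $\Delta:=5D^5$. Recall that $\bK$ is the algebraic closure of $\Fp$ in $\Omega$ and that $\Omega'=\Omega\smallsetminus\bK$. A \emph{coset} means a set of the form $u+\bK$. We refer to \cite{Sti} for the basic facts on function fields used below.

\begin{lem}\label{lem:sparse}
Every nonempty finite set $E\subset\Omega'$ contains an element $u$ such that
\[
\abs{E\cap(u+\bK)}\leq\Delta\qquad\text{or}\qquad\abs{f(E)\cap(f(u)+\bK)}\leq\Delta.
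\]
\end{lem}

We first deduce Proposition \ref{prop:generic}. The argument is a version of the usual bound on the spectral radius of a graph which has an orientation with small out-degrees \cite{Hayes}.

\begin{proof}[Proof of Proposition \ref{prop:generic}]
It is enough to bound the norm of $R\one_ETR$ for finite sets $E\subset\Omega'$. Take $u$ as in Lemma \ref{lem:sparse}. In the first case, move $E\cap(u+\bK)$ to a set $E_1$. In the second, move $E\cap f^{-1}(f(u)+\bK)$ to a set $E_2$. Repeating this with what remains, we get a partition $E=E_1\sqcup E_2$ such that each coset contains at most $\Delta$ points of $E_1$ and at most $\Delta$ points of $f(E_2)$.

The operator $R$ acts separately on each coset, and its rows and columns have $\ell^2$ norm $L^{-1/2}$. Hence $R\one_{E_1}$ and $\one_{f(E_2)}R$ have norm at most $\sqrt{\Delta/L}$. Also $\norm R\leq1$ and $\norm T\leq\sqrt D$. Since
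\[
R\one_ETR=R\one_{E_1}TR+R\one_{E_2}T\one_{f(E_2)}R,
\]
we obtain $\norm{R\one_ETR}^2\leq4D\Delta/L=20D^6/L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
Suppose that $E$ is a counterexample. We will construct an infinite path in $E$ along which the generated field keeps growing.

Let $\Sigma\subset\bK$ be the set of critical values of $f$ and $\Sigma':=f^{-1}(\Sigma)$, so that $\abs\Sigma\leq D$ and $\abs{\Sigma'}\leq D^2$. For $u\in\Omega'$, let $\cN(u)\subset\Omega$ be the Galois closure of the separable extension $\bK(u)/\bK(f(u))$. It is Galois over both fields, of degree dividing $D!$, hence prime to $p$. It is unramified over $\bK(f(u))$ at all finite values of $f(u)$ outside $\Sigma$. So it is unramified over $\bK(u)$ at all finite values of $u$ outside $\Sigma'$.

\medskip\noindent\emph{Construction of the path.}
We choose $u_1,u_2,\ldots\in E$. Put
\[
(z_j,z_j'):=\begin{cases}(u_j,f(u_j))&\text{if $j$ is odd,}\\ (f(u_j),u_j)&\text{if $j$ is even.}\end{cases}
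\]
We require that $z_{j+1}=z_j'+s_j$ with $s_j\in\bK$. Since $E$ is a counterexample, more than $\Delta$ values of $s_j$ are available at each step. Define
\[
\Lambda_j:=\begin{cases}\Sigma&\text{if $j$ is odd,}\\ \Sigma'\cup f^{-1}(\Sigma+s_{j-1})&\text{if $j$ is even,}\end{cases}
\]
so that $\abs{\Lambda_j}\leq2D^2$. We choose $s_j$ so that
\begin{equation}\label{eq:choice}
\begin{aligned}
&(\Lambda_j+s_j)\cap\Sigma=\emptyset&&\text{if $j$ is odd,}\\
&(\Lambda_j+s_j)\cap\Sigma'=\emptyset\ \text{ and $f$ is injective on }\Lambda_j+s_j&&\text{if $j$ is even.}
\end{aligned}
\end{equation}
For $a\neq a'$, the polynomial $f(a+s)-f(a'+s)$ in $s$ is nonzero of degree less than $D$. So \eqref{eq:choice} excludes at most $2D^4+4D^5\leq\Delta$ values, and the construction can be continued forever.

Put $\cN_j:=\cN(u_j)$ and $\cK_j:=\bK(z_j')=\bK(z_{j+1})$. Both $\cN_j$ and $\cN_{j+1}$ are Galois extensions of $\cK_j$. For $i\leq j$, let $\cL_{i,j}$ be the compositum $\cN_i\cN_{i+1}\cdots\cN_j$.

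\begin{claim}
For all $1\leq i\leq j$:
\begin{enumerate}[label=(\alph*)]
\item if $i<j$, then $\cL_{i,j-1}\cap\cN_j=\cK_{j-1}$;
\item for every $b\in\bK\smallsetminus\Lambda_j$, the function $z_j'-b$ has a simple zero at some place of $\cL_{i,j}$.
\end{enumerate}
\end{claim}

We prove this by induction on $j-i$. If $i=j$, then (b) holds because $\cN_j/\cK_j$ is unramified at $z_j'=b$. Let $i<j$. The induction hypothesis (b) for the pair $(i,j-1)$ reads:
\begin{equation}\label{eq:simple}
\text{for all }a\in\bK\smallsetminus(\Lambda_{j-1}+s_{j-1}),\quad z_j-a\text{ has a simple zero in }\cL_{i,j-1}.
\end{equation}

\medskip\noindent\emph{Proof of (a).}
Let $\cE:=\cL_{i,j-1}\cap\cN_j$. We first show that $\cE$ is Galois over $\cK_{j-1}$. Put $\cL:=\cL_{i+1,j-1}$ if $j>i+1$, and $\cL:=\cK_i$ if $j=i+1$. The field $\cL$ contains $\cK_i$, so $\cL_{i,j-1}=\cN_i\cL$ is Galois over $\cL$. Moreover $\cL\cap\cN_j=\cK_{j-1}$: this is trivial if $j=i+1$, and is (a) for the pair $(i+1,j)$ otherwise. Therefore every automorphism of $\cN_j$ over $\cK_{j-1}$ extends to an automorphism of $\Omega$ fixing $\cL$. This extension preserves $\cL_{i,j-1}$, hence also $\cE$. So $\cE/\cK_{j-1}$ is Galois.

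Suppose that $\cE\neq\cK_{j-1}=\bK(z_j)$. The degree of this Galois extension is prime to $p$, so it is tamely ramified. By the Riemann--Hurwitz formula it cannot be ramified only at infinity. So it is ramified above some finite value $z_j=a$. Being Galois, it is ramified at \emph{every} place above this value. Thus $z_j-a$ has no simple zero in $\cE$, nor in the larger field $\cL_{i,j-1}$. By \eqref{eq:simple}, $a\in\Lambda_{j-1}+s_{j-1}$. On the other hand $\cE\subseteq\cN_j$, so $a\in\Sigma$ if $j$ is even and $a\in\Sigma'$ if $j$ is odd. This contradicts \eqref{eq:choice} at step $j-1$.

\medskip\noindent\emph{Proof of (b).}
Let $b\notin\Lambda_j$. We look for a place $\mathfrak p$ of $\cN_j$ at which $z_j'$ takes the value $b$ and $z_j$ takes a finite value $a\notin\Lambda_{j-1}+s_{j-1}$.
\begin{itemize}
\item If $j$ is even, any place with $z_j'=b$ will do, since $a=f(b)\notin\Sigma+s_{j-1}$.
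\item If $j$ is odd, $b$ is not a critical value, so it has at least two preimages under $f$. By \eqref{eq:choice}, at most one of them lies in $\Lambda_{j-1}+s_{j-1}$. Let $a$ be another one, and take any place with $z_j=a$.
\end{itemize}

Since $b\notin\Lambda_j$, the function $z_j'-b$ is a local parameter at $\mathfrak p$. This gives an embedding of $\cN_j$ in the field of Laurent series $\bK((z_j'-b))$. In this field $z_j-a$ has positive valuation, so it contains $\bK((z_j-a))$. By \eqref{eq:simple}, $\cL_{i,j-1}$ embeds in $\bK((z_j-a))$. The two embeddings agree on $\cK_{j-1}$.

As $\cN_j/\cK_{j-1}$ is Galois, (a) shows that $\cL_{i,j-1}$ and $\cN_j$ are linearly disjoint over $\cK_{j-1}$. So the two embeddings combine into an embedding of $\cL_{i,j}$ in $\bK((z_j'-b))$. At the corresponding place, $z_j'-b$ has a simple zero. This proves the claim.

\medskip\noindent\emph{End of the proof.}
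Since $E$ is finite, there are $i<j$ with $j$ even and $u_i=u_j$. Then $\cN_j\subseteq\cL_{i,j-1}$, and (a) gives $\cN_j=\cK_{j-1}=\bK(f(u_j))$. This is impossible, because $u_j\in\cN_j$ has degree $\deg f\geq2$ over $\bK(f(u_j))$.
\end{proof}

\end{document}
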